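\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=30truemm]{geometry}
\usepackage{hyperref}

\title{The Iitaka--Viehweg inequality for log canonical fibrations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exam}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\newtheorem{step}{Step}
\newtheorem*{claim*}{Claim}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\I}{\mathbb{I}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\trdeg}{tr.deg}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\dv}{div}

\begin{document}

\begin{abstract}
We prove Viehweg's refinement of the Iitaka inequality for all log canonical fibrations. The variation that enters is that of the minimal lc center dominating the Iitaka base of a fiber. This is optimal: on a toroidal model, this variation equals the Iitaka dimension of the relative log canonical divisor minus the log Kodaira dimension of the fiber. We deduce Viehweg hyperbolicity and the Kebekus--Kov\'acs inequalities for log smooth families of lc pairs of any nonnegative Kodaira dimension.
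\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Varieties are complex unless another ground field is named, and boundaries have rational coefficients.

Let $f\colon X\to Y$ be a fibration of smooth projective varieties with general fiber $F$. Iitaka conjectured that $\kappa(X)\geq\kappa(F)+\kappa(Y)$. Viehweg \cite{viehweg} predicted that the moduli of the fibers also contribute: if $\kappa(Y)\geq0$, then $\kappa(X)-\kappa(F)$ should be at least the number of birational moduli of the fibers. Kawamata \cite{kawamata} proved both statements when $F$ has a good minimal model.

Hashizume \cite{hashizume} extended the first half of Kawamata's theorem to pairs, by proving the log Iitaka conjecture for abundant fibers. That conjecture is now known in general \cite{openai-iitaka}, and so is the existence of good minimal models \cite{openai-abundance,hjl}. We are concerned with the second half, which involves the variation. For open varieties its literal translation is false.

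\begin{exam}\label{exam}
Let $p$ be a general quartic polynomial on $\mathbb{A}^{4}$, and consider $p\colon U=\{p\neq0\}\to\mathbb{G}_{m}$. The variety $U$ is the complement of a simple normal crossing divisor of degree $5$ in $\mathbb{P}^{4}$. A general fiber is the complement of a smooth hyperplane section in a smooth quartic threefold $Q_{t}$. So the total space, the base and the fiber all have log Kodaira dimension zero. But the pencil has nodal members, hence is not isotrivial, and birational smooth quartic threefolds are isomorphic \cite{im}. The birational type of the fiber therefore varies. See \cite{bfpt} for related examples.
\end{exam}

What stays constant in this example is the K3 surface at infinity. In general, let $(F,\Delta_{F})$ be an lc pair with $\kappa(F,K_{F}+\Delta_{F})\geq0$. On a dlt good minimal model, take a stratum that is minimal among those dominating the base of the Iitaka fibration, where the model itself counts as a stratum. Following Koll\'ar, we call the pair obtained by adjunction the \emph{source} of $(F,\Delta_{F})$. We write $\Var(f)$ for the number of moduli of the sources of the fibers of $f$, up to crepant birational equivalence (Definition \ref{defnvar}).

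If the fiber is klt, or of log general type, or not uniruled, then the source is the whole minimal model. In particular, when $\Delta_{F}=0$, $\Var(f)$ is Viehweg's variation. Beyond Kawamata's theorem, the closest results relating variation to the Iitaka dimension concern the following cases:
\begin{itemize}
\item fibers of log general type (\cite{kollar-subadd}, \cite{kp}, \cite{px}),
\item log Calabi--Yau fibers (\cite{ambro}, \cite{fg}, \cite{bfmt}),
\item projective fibers without boundary over an open base (\cite{openai-variation}).
\end{itemize}

We prove the inequality for arbitrary lc fibers.

\begin{thm}\label{thmviehweg}
Let $f\colon X\to Y$ be a surjective morphism of smooth projective varieties with connected fibers. Let $\Delta$ be a boundary on $X$ with simple normal crossing support, and let $B$ be a reduced simple normal crossing divisor on $Y$ with $\Supp f^{*}B\subset\lfloor\Delta\rfloor$. Let $(F,\Delta_{F})$ be a very general fiber. If $\kappa(F,K_{F}+\Delta_{F})\geq0$ and $\kappa(Y,K_{Y}+B)\geq0$, then
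$$\kappa(X,K_{X}+\Delta)\geq\kappa(F,K_{F}+\Delta_{F})+\max\{\kappa(Y,K_{Y}+B),\,\Var(f)\}.$$
\end{thm}

Our second result is about \emph{log smooth families}. These are projective morphisms $(U,\Delta)\to V$ with connected fibers, where $\Delta$ is a boundary with simple normal crossing support and $U$ and all strata of $\Supp\Delta$ are smooth over $V$.

\begin{cor}\label{corhyp}
Let $f\colon(U,\Delta)\to V$ be a log smooth family over a smooth quasi-projective variety, and suppose that its fibers satisfy $\kappa(F,K_{F}+\Delta_{F})\geq0$.
\begin{enumerate}
\item If $\Var(f)=\dim V$, then $V$ is of log general type.
\item If $\overline{\kappa}(V)\geq0$, then $\Var(f)\leq\overline{\kappa}(V)$.
\end{enumerate}
\end{cor}

Part (1) is the log canonical form of Viehweg's hyperbolicity conjecture; for $\Delta=0$ see \cite{vz,cp,ps}. Part (2) is the inequality of the Kebekus--Kov\'acs conjecture. Wei and Wu \cite{ww1,ww2} proved both for fibers of log general type.

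Both results come from the next theorem. Its first part adds the variation to \cite[Theorem 1.4 (1)]{hashizume}. Its second part shows that $\Var(f)$ cannot be replaced there by any larger invariant of the generic fiber.

\begin{thm}\label{thmmain}
Let $f\colon(X,\Delta)\to(Y,B)$ be as in Theorem \ref{thmviehweg}, with $\kappa(F,K_{F}+\Delta_{F})\geq0$ but with no assumption on $\kappa(Y,K_{Y}+B)$. Put $L=K_{X}+\Delta-f^{*}(K_{Y}+B)$.
\begin{enumerate}
\item For every $\Q$-divisor $N$ on $Y$ with $\kappa(Y,N)\geq0$,
$$\kappa(X,L+f^{*}N)\geq\kappa(F,K_{F}+\Delta_{F})+\max\{\kappa(Y,N),\,\Var(f)\}.$$
\item Suppose that $f$ is toroidal, in the sense that $f^{*}\Omega^{1}_{Y}(\log B)$ is a subbundle of $\Omega^{1}_{X}(\log D)$ for some reduced simple normal crossing divisor $D\geq\Delta$. Then
$$\kappa(X,L)=\kappa(F,K_{F}+\Delta_{F})+\Var(f).$$
\end{enumerate}
\end{thm}

By \cite{ak}, every fibration becomes toroidal after birational modifications and an enlargement of $B$. Exceptional divisors and divisors over $B$ are given coefficient one, so the sources do not change.

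The proof uses two recent theorems, which we cite from preprints: the existence of good minimal models, and the b-semiampleness of the moduli part \cite{bfmt}. We first restrict to the source, an idea used in \cite{fg}. As in \cite{hashizume}, the canonical bundle formula then produces a family of pairs of log general type. By moving the divisor that represents the moduli part, we show that sections of multiples of $L$ detect the Iitaka base, the discriminant, and the moduli of the Calabi--Yau fibers. Lemma \ref{lemdescent} shows that if these three are constant, then so is the source.

We do not settle whether Corollary \ref{corhyp} remains true for the birational variation of the whole fiber. The family in Example \ref{exam} is not log smooth, so it does not decide this.

Section \ref{sec2} contains the definitions and the results we quote. The proofs are in Section \ref{sec3}.

\section{Preliminaries}\label{sec2}

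Our terminology for pairs is that of \cite{kollar-sing}. A \emph{contraction} is a projective surjective morphism of normal varieties with connected fibers. Two pairs are \emph{crepant birational} if there is a birational map between them such that their crepant pullbacks to a common resolution coincide.

We also work over algebraically closed extensions of $\C$ of finite transcendence degree. Such a field is abstractly isomorphic to $\C$, so the quoted results apply to it. Transcendence degrees are taken over $\C$.

\begin{thm}[\cite{openai-abundance}, {\cite[Theorem 1.1]{hjl}}]\label{thmgmm}
Let $(X,\Delta)$ be an lc pair, projective over a quasi-projective variety $Y$. If $K_{X}+\Delta$ is pseudo-effective over $Y$, then $(X,\Delta)$ has a good minimal model over $Y$.
\end{thm}

For a log smooth pair, a $\Q$-factorial dlt good minimal model is then reached by a minimal model program with scaling.

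\begin{defn}[Source]\label{defnsource}
Let $(F,\Delta_{F})$ be a projective lc pair with $\kappa(F,K_{F}+\Delta_{F})\geq0$. Choose a dlt good minimal model $(F^{m},\Delta^{m})$, with Iitaka fibration $F^{m}\to Z$. Its \emph{strata} are $F^{m}$ and the lc centers. Let $S$ be minimal among the strata that map onto $Z$, and define $\Delta_{S}$ by adjunction: $K_{S}+\Delta_{S}=(K_{F^{m}}+\Delta^{m})|_{S}$. We call $(S,\Delta_{S})$ the \emph{source} of $(F,\Delta_{F})$.
\end{defn}

The crepant birational class of the source is independent of the choices, by \cite[Theorems 4.40 and 4.45]{kollar-sing}. The divisor $K_{S}+\Delta_{S}$ is semiample of Iitaka dimension $\dim Z$. By minimality, $(S,\Delta_{S})$ is klt over the generic point of $Z$.

If $S\neq F^{m}$, then a component of $\lfloor\Delta^{m}\rfloor$ dominates $Z$, and the general fiber of $F^{m}\to Z$ is uniruled. This justifies the description of the source given in the introduction.

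\begin{defn}[Variation]\label{defnvar}
Let $f\colon(X,\Delta)\to Y$ be a contraction whose geometric generic fiber is an lc pair of nonnegative Kodaira dimension. Consider the algebraically closed fields $\C\subset k\subset\overline{\C(Y)}$ such that the source of this fiber is crepant birational to the base change of a pair over $k$. We define $\Var(f)$ to be the smallest value of $\trdeg k$.
\end{defn}

\begin{defn}[Iitaka field]
Let $L$ be a $\Q$-Cartier divisor on a normal projective variety $Z$ with $\kappa(Z,L)\geq0$. We denote by $\I(L)$ the algebraic closure in $\overline{\C(Z)}$ of the field generated by ratios of sections of multiples of $L$.
\end{defn}

We have $\trdeg\I(L)=\kappa(Z,L)$. The field $\I(L)$ is unchanged by a generically finite pullback. If $\kappa(Z,L')\geq0$, then $\I(L+L')$ contains both $\I(L)$ and $\I(L')$.

Next we measure the poles of relative forms. For a rational $m$-canonical form $\sigma$ and a divisorial valuation $v=c\cdot\ord_{E}$, put
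$$a_{v}(\sigma)=c\left(1+\tfrac{1}{m}\ord_{E}(\sigma)\right).$$
By the ramification formula, this number does not change when we pass to a finite extension of the function field and extend $v$. If $\sigma$ is a section of $m(K_{X}+\Delta)$ for an lc pair $(X,\Delta)$, then $a_{v}(\sigma)\geq0$ for every $v$ centered on $X$.

\begin{defn}[Vertically logarithmic forms]
Let $X\to Y$ be dominant of relative dimension $n$, and let $\sigma\in(\Omega^{n}_{\C(X)/\C(Y)})^{\otimes m}$. Let $v$ be a divisorial valuation of $\C(X)$ that is nontrivial on $\C(Y)$. Its restriction is a multiple of $\ord_{P}$ for a prime divisor $P$ over $Y$. Choose a rational canonical form $\eta_{P}$ on $Y$ with a simple pole along $P$. We call $\sigma$ \emph{vertically logarithmic} if $a_{v}(\sigma\wedge\eta_{P}^{m})\geq0$ for all such $v$.
\end{defn}

This property is unaffected by compatible finite extensions of $\C(Y)$ and $\C(X)$.

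We now recall the canonical bundle formula. Let $g\colon(S,\Delta_{S})\to Z$ be a contraction from a projective lc pair, and suppose that $K_{S}+\Delta_{S}\sim_{\Q}g^{*}D_{Z}$. The \emph{discriminant} is $B_{Z}=\sum_{P}(1-c_{P})P$, where $c_{P}$ is the lc threshold of $g^{*}P$ over the generic point of $P$. It is a boundary. On a resolution $\pi\colon Z_{1}\to Z$, the same definition, applied to a crepant model of $S$, gives a divisor $B_{1}$ with coefficients at most one. The \emph{moduli part} $M_{1}$ is defined by $K_{Z_{1}}+B_{1}+M_{1}=\pi^{*}D_{Z}$.

\begin{thm}\label{thmcbf}
In this situation, suppose that the generic fiber of $g$ is klt. Let $(V,\Gamma)$ be the geometric generic fiber. For every sufficiently high resolution $Z_{1}$, the following hold.
\begin{enumerate}
\item \textup{(\cite{bfmt})} $M_{1}$ is semiample.
\item \textup{(\cite[Theorem 3.3]{ambro})} $(V,\Gamma)$ is isomorphic to the base change of a pair over $\I(M_{1})$.
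\item \textup{(\cite[Proposition 4.6]{ambro})} ${\rm Aut}^{0}(V,\Gamma)$ is an abelian variety.
\end{enumerate}
\end{thm}

Finally, we need the positivity of stable families.

\begin{thm}[{\cite[Section 6]{kp}, \cite[Proposition 2.15]{px}}]\label{thmstable}
Let $(Z',\Psi')$ be a projective lc pair over an algebraically closed field $k'\supset\C$, with $K_{Z'}+\Psi'$ ample. Then there is a stable family $(\mathcal{Z},\Psi_{\mathcal{Z}})\to T$ of maximal variation over a normal projective variety, together with an embedding $\C(T)\subset k'$, whose base change to $k'$ is $(Z',\Psi')$. For such a family, $K_{\mathcal{Z}/T}+\Psi_{\mathcal{Z}}$ is big.
\end{thm}

\begin{rem}\label{remunique}
Suppose that this $(Z',\Psi')$ is the base change of a pair $(Z_{0},\Psi_{0})$ over an algebraically closed subfield $k\subset k'$. Then every component of $\Psi'$ is defined over $k$. Moreover, the subfield $k(Z_{0})\subset k'(Z')$ depends only on $(Z',\Psi')$ and $k$. Indeed, the scheme of isomorphisms between two stable pairs over $k$ is finite, so all its $k'$-points are defined over $k$.
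\end{rem}

\section{Proof of Theorem \ref{thmmain}, Theorem \ref{thmviehweg} and Corollary \ref{corhyp}}\label{sec3}

We begin with two lemmas. The first is the comparison with a stable family, as in \cite{kollar-subadd,kp}, stated so as to keep track of the Iitaka field.

\begin{lem}\label{lembig}
Let $Y$ be smooth and projective, and let $B$ be a reduced simple normal crossing divisor on $Y$. Let $h\colon(Z,\Psi)\to Y$ be a surjective morphism from a projective lc pair. Suppose that $K_{Z}+\Psi$ is big over $Y$, and that every prime divisor of $Z$ mapping into $B$ has coefficient one in $\Psi$. Put $L_{Z}=K_{Z}+\Psi-h^{*}(K_{Y}+B)$.

Let $k'$ be the algebraic closure of $\C(Y)$ in $\overline{\C(Z)}$, and let $(Z',\Psi')$ be the component of the geometric generic fiber with function field $k'\cdot\C(Z)$. Then $\kappa(Z,L_{Z})\geq0$. Moreover, the lc model of $(Z',\Psi')$ is the base change of a pair $(Z_{0},\Psi_{0})$ over $k=\I(L_{Z})\cap k'$, and $k(Z_{0})\subset\I(L_{Z})$.
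\end{lem}

\begin{proof}
The lc model exists by Theorem \ref{thmgmm}. Apply Theorem \ref{thmstable} to it. Choose a finite extension $K_{1}\subset k'$ of $\C(Y)$ that contains $\C(T)$ and over which $Z'$ and the map $Z'\dashrightarrow\mathcal{Z}_{k'}$ are defined. Let $\widetilde{Z}$ be the normalization of $Z$ in $K_{1}\cdot\C(Z)$. For $m$ sufficiently divisible, a section $\sigma$ of $m(K_{\mathcal{Z}/T}+\Psi_{\mathcal{Z}})$ defines a rational relative $m$-canonical form on $\widetilde{Z}$.

This form is vertically logarithmic. Indeed, let $P$ be a divisor on a model of $K_{1}$. Since $T$ is projective, we can pull the stable family back to the local ring of $P$. The resulting pair stays lc when we add the special fiber, and $\sigma\wedge\eta_{P}^{m}$ is a log pluricanonical form of this lc pair.

We claim that $\sigma$ is a regular section of the pullback of $mL_{Z}$. Let $E\subset Z$ be a prime divisor with coefficient $\psi$ in $\Psi$, and let $v$ be an extension of $\ord_{E}$ to $\widetilde{Z}$. Let $\eta$ generate $K_{Y}+B$ at the generic point of $h(E)$. We must show that
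$$a_{v}(\sigma\wedge\eta^{m})\geq1-\psi.$$
If $E$ is horizontal, this holds because $\sigma$ is a section of $m(K_{Z'}+\Psi')$. Otherwise $v|_{\C(Y)}=e\cdot\ord_{P}$ for an integer $e\geq1$. Let $\alpha\geq0$ be the log discrepancy of $P$ for $(Y,B)$. Since $\sigma$ is vertically logarithmic, $a_{v}(\sigma\wedge\eta^{m})\geq e\alpha$. If $h(E)\subset B$, then $\psi=1$. If $h(E)\not\subset B$, then $\alpha\geq1$. The claim follows in both cases.

Since $K_{\mathcal{Z}/T}+\Psi_{\mathcal{Z}}$ is big, we obtain $\kappa(Z,L_{Z})\geq0$ and $\C(\mathcal{Z})\subset\I(L_{Z})$. In particular $\C(T)\subset k$, and we may take $Z_{0}=\mathcal{Z}_{k}$.
\end{proof}

The second lemma descends a Calabi--Yau fibration to a smaller field. Isotriviality statements of this kind go back to \cite{kawamata,ambro}. The point here is that the generic fiber cannot be twisted in a way that moves.

\begin{lem}\label{lemdescent}
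Let $\C\subset k\subset k'$ be algebraically closed fields of finite transcendence degree, and let $Z_{0}$ be a normal projective variety over $k$. Let $g\colon(S',\Delta')\to Z_{0}\otimes k'$ be a contraction from an lc pair, with klt generic fiber, such that $K_{S'}+\Delta'$ is $\Q$-linearly equivalent to a pullback. Suppose that
\begin{enumerate}
\item[(a)] the discriminant of $g$ is the base change of a divisor $B_{0}$ on $Z_{0}$, and
\item[(b)] the geometric generic fiber of $g$ is isomorphic to the base change of a pair $(V,\Gamma)$ over $\overline{k(Z_{0})}$.
\end{enumerate}
Then $(S',\Delta')$ is crepant birational to the base change of a pair over $k$.
\end{lem}

\begin{proof}
Spread $g$ out to a contraction $(\mathcal{S},\Delta_{\mathcal{S}})\to Z_{0}\times T$, where $T$ is a smooth affine $k$-variety with $k(T)\subset k'$. After shrinking $T$, we may assume that:
\begin{itemize}
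\item the pair is lc, and its log canonical divisor is $\Q$-linearly a pullback;
\item the discriminant is $B_{0}\times T$;
\item for each $t\in T(k)$, the fiber $\mathcal{S}_{t}\to Z_{0}$ is a contraction from an lc pair with discriminant $B_{0}$.
\end{itemize}
The last condition follows from generic smoothness on a log resolution. We are free to replace $T$ by a connected finite \'etale cover.

Put $K_{0}=k(Z_{0})$. Restricting to the generic point of $Z_{0}$ gives a fibration $\mathcal{V}\to T_{K_{0}}$ with discriminant zero. We will show that its generic fiber becomes constant over a cover of $T$. All isomorphisms of fibers below are isomorphisms of pairs.

\setcounter{step}{0}
\begin{step}
We first work over $\overline{K}_{0}$. Put $\overline{T}=T_{\overline{K}_{0}}$, and let $R$ be its function field. Let $G={\rm Aut}(V,\Gamma)$ and $A=G^{0}$. By Theorem \ref{thmcbf} (3), $A$ is an abelian variety, so the components of $G$ are proper.

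By (b), there is an isomorphism $V_{R'}\simeq\mathcal{V}_{R'}$ over a finite Galois extension $R'/R$. It gives a cocycle $\gamma\mapsto c_{\gamma}\in G(R')$. Let $T'$ be the normalization of $\overline{T}$ in $R'$. Each $c_{\gamma}$ is regular in codimension one on $T'$.

\begin{claim*}
If $\gamma$ lies in the inertia group of a prime divisor $P'\subset T'$, then $c_{\gamma}|_{P'}$ is the identity.
\end{claim*}

Let $P\subset\overline{T}$ be the image of $P'$, and let $e$ be the ramification index. We work over the generic points of these divisors. The discriminant is zero, so the pair on $\mathcal{V}$ stays lc when we add the fiber over $P$. As the boundary is effective, any component $E$ of this fiber has multiplicity one, and it is an lc place of the enlarged pair.

Pull the enlarged pair back crepantly to the function field of $V\times T'$, and compare it with
$$(V\times T',\ \Gamma\times T'+V\times P').$$
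The two agree on the generic fiber, and both log canonical divisors are $\Q$-linearly trivial over the base. So they differ by a multiple of the fiber over $P'$. Both are sub-lc and have an lc place over $P'$, so this multiple is zero.

The displayed pair is plt, and its only lc place is $V\times P'$. Hence $V\times P'$ lies over $E$. Its ramification index over $E$ is $e$, because $E$ has multiplicity one. Thus the inertia group of $V\times P'$ has order $e$, and so it is the whole inertia group of $P'$. Therefore $\gamma$ acts trivially on $V\times P'$, which proves the claim.
\end{step}

\begin{step}
The image of the cocycle in $G/A$ is a homomorphism, which kills all inertia groups by the claim. By purity of the branch locus, it defines a finite \'etale cover of $\overline{T}$. In characteristic zero every such cover comes from $T$. After replacing $T$, we may therefore assume that the cocycle takes values in $A(R')$.

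The group $H^{1}(R,A)$ is torsion, so our class comes from $H^{1}(R,A[l])$ for some $l>0$. Changing $R'$ and the isomorphism, we may assume that the cocycle is a homomorphism to the finite group $A[l](\overline{K}_{0})$. By the claim it is unramified, and a further cover of $T$ kills it. We have now obtained an isomorphism $V_{R}\simeq\mathcal{V}_{R}$.
\end{step}

\begin{step}
We descend from $\overline{K}_{0}$ to $K_{0}$. The set $T(k)$ is dense in $\overline{T}$, so the isomorphism just found extends over a neighborhood of some $t_{0}\in T(k)$. We use it to identify $(V,\Gamma)$ with the fiber $\mathcal{V}_{t_{0}}$. Then $V$ and $A$ are defined over $K_{0}$.

Any two isomorphisms $V_{R}\simeq\mathcal{V}_{R}$ differ by a rational map $\overline{T}\dashrightarrow G$. Such a map is a morphism, since $\overline{T}$ is smooth and each component of $G$ is a torsor under $A$. So all these isomorphisms are defined at $t_{0}$. Those that restrict to the identity at $t_{0}$ form a torsor under
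$$\Lambda={\rm Mor}\bigl((\overline{T},t_{0}),(A,0)\bigr)={\rm Hom}_{\overline{K}_{0}}(J,A),$$
where $(T,t_{0})\to(J,0)$ is the Albanese morphism to an abelian variety over $k$. This torsor has a class in $H^{1}(\Gal(\overline{K}_{0}/K_{0}),\Lambda)$, of some finite order $l$.

Let $T_{1}$ be the component through $(t_{0},0)$ of the pullback of $l\colon J\to J$ to $T$, and let $\Lambda_{1}$ be the corresponding group for $T_{1}$. The pullback map $\Lambda\to\Lambda_{1}$ is $l$ times a Galois equivariant homomorphism, so it kills the class. Over $T_{1}$ there is thus a Galois invariant isomorphism. In other words, $S'$ and $\mathcal{S}_{t_{0}}\otimes k'$ have isomorphic generic fibers over $Z_{0}\otimes k'$.
\end{step}

\begin{step}
It remains to check that the resulting birational map is crepant. On a common resolution, the difference of the two crepant boundaries is vertical and $\Q$-linearly trivial over $Z_{0}\otimes k'$. It is therefore the pullback of a $\Q$-Cartier divisor on $Z_{0}\otimes k'$. That divisor is the difference of the two discriminants, which is zero. \qedhere
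\end{step}
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmmain}]
Put $\kappa=\kappa(F,K_{F}+\Delta_{F})$.

\setcounter{step}{0}
\begin{step}
We pass to the source.

Run a minimal model program over $Y$ to reach a dlt good minimal model $(X^{m},\Delta^{m})$. Let $X^{m}\to Z^{m}$ be its relative Iitaka fibration. Let $S$ be minimal among the strata that map onto $Z^{m}$, and define $\Delta_{S}$ by adjunction. Each component of the geometric generic fiber of $(S,\Delta_{S})\to Y$ is a source of the geometric generic fiber of $f$.

Let $S\overset{g}{\to}Z\to Z^{m}$ be the Stein factorization, and let $h\colon Z\to Y$ be the induced morphism. The generic fiber of $g$ is klt, and $K_{S}+\Delta_{S}\sim_{\Q}g^{*}D_{Z}$ with $D_{Z}$ ample over $Y$. Put $L_{Z}=D_{Z}-h^{*}(K_{Y}+B)$. The transform of $L$ on $X^{m}$ and the divisor $L_{Z}$ are pullbacks of one divisor on $Z^{m}$. Hence
\begin{equation}\label{eqkappa}
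\kappa(X,L+f^{*}N)=\kappa(Z,L_{Z}+h^{*}N).
\end{equation}

A prime divisor of $S$ mapping into $B$ lies in a component of $\lfloor\Delta^{m}\rfloor$ that does not contain $S$. So it has coefficient one in $\Delta_{S}$. It follows that every prime divisor of $Z$ mapping into $B$ has coefficient one in the discriminant $B_{Z}$ of $g$.

Define $k'$ and $Z'$ as in Lemma \ref{lembig}, so that $\dim Z'=\kappa$. Let $(S',\Delta')\to Z'$ be the source lying over $Z'$.
\end{step}

\begin{step}
We descend $Z'$ and the discriminant.

Choose a log resolution $\pi\colon Z_{1}\to Z$ as in Theorem \ref{thmcbf}, and a sufficiently divisible $q\geq2$ such that $|qM_{1}|$ is free. Fix a general member $H\in|qM_{1}|$, and put $\Psi=B_{Z}+\frac{1}{q}\pi_{*}H$. Then $(Z,\Psi)$ is lc and $K_{Z}+\Psi\sim_{\Q}D_{Z}$.

By Lemma \ref{lembig}, $\kappa(Z,L_{Z})\geq0$. Put $k=\I(L_{Z})\cap k'$. Since $D_{Z}$ is ample over $Y$, the lemma also shows that $(Z',\Psi|_{Z'})$ is the base change of a pair $(Z_{0},\Psi_{0})$ over $k$, with
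\begin{equation}\label{eqfield}
k(Z_{0})\subset\I(L_{Z}).
\end{equation}
In particular, the discriminant $B_{Z}|_{Z'}$ of $S'\to Z'$ is defined over $k$.

Now let $H'\in|qM_{1}|$ be any other general member. The same argument applies to $B_{Z}+\frac{1}{2q}\pi_{*}(H+H')$, with the same $L_{Z}$ and the same field $k$. It gives a $k$-structure on $Z'$ for which all components of this boundary are defined over $k$. That is also a $k$-structure on $(Z',\Psi|_{Z'})$, so by Remark \ref{remunique} it is the one given by $Z_{0}$. We conclude:
\begin{itemize}
\item[($*$)] for general $H'\in|qM_{1}|$, the divisor $(\pi_{*}H')|_{Z'}$ is the base change of a divisor on $Z_{0}$.
\end{itemize}
\end{step}

\begin{step}
We show that $\I(M_{1})\subset\overline{k(Z_{0})}$.

Let $\Theta$ be the sum of the strict transform of $B_{Z}$ and the reduced exceptional divisor of $\pi$. Then $K_{Z_{1}}+\Theta+M_{1}=\pi^{*}D_{Z}+E$, with $E$ effective and exceptional. For small rational $\epsilon>0$, the pair $(Z_{1},\Theta+\frac{1-\epsilon}{q}H)$ satisfies the assumptions of Lemma \ref{lembig}. So $\kappa(Z_{1},\pi^{*}L_{Z}+E-\epsilon M_{1})\geq0$, and therefore
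$$\I(M_{1})\subset\I(\pi^{*}L_{Z}+E)=\I(L_{Z}).$$

Let $\varphi=s_{1}/s_{0}$ be the ratio of two general sections of $qM_{1}$. The field $\I(M_{1})$ is algebraic over the field generated by such ratios, so it suffices to prove that $\varphi\in k(Z_{0})$.

If $\varphi\in k'$, then $\varphi\in\I(L_{Z})\cap k'=k$. Suppose that $\varphi\notin k'$. By ($*$), the divisors of $\varphi$ and $\varphi-1$ on $Z'$ are defined over $k$. So we can write $\varphi=a\varphi_{0}$ and $\varphi-1=b\varphi_{1}$, with $a,b\in k'$ and $\varphi_{0},\varphi_{1}\in k(Z_{0})$. The functions $\varphi_{0}$ and $\varphi_{1}$ are linearly independent over $k'$, and $a\varphi_{0}-b\varphi_{1}=1$. Since $k(Z_{0})$ and $k'$ are linearly disjoint over $k$, this forces $a,b\in k$. Hence $\varphi\in k(Z_{0})$.
\end{step}

\begin{step}
We prove (1).

Step 2 gives assumption (a) of Lemma \ref{lemdescent}. Step 3 and Theorem \ref{thmcbf} (2) give assumption (b). So the source is crepant birational to a pair defined over $k$, and
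\begin{equation}\label{eqvar}
\Var(f)\leq\trdeg k.
\end{equation}
By \eqref{eqfield}, the field $\I(L_{Z}+h^{*}N)$ contains the subfields $k$ and $\I(N)$ of $k'$. It also contains $\kappa$ elements of $k(Z_{0})$ that are algebraically independent over $k'$. Its transcendence degree is thus at least $\kappa+\max\{\kappa(Y,N),\Var(f)\}$. Now (1) follows from \eqref{eqkappa}.
\end{step}

\begin{step}
We prove (2). By (1) with $N=0$, only the upper bound is needed.

Let $\sigma$ be a section of $mL$, with $m$ even and sufficiently divisible. Since $f$ is toroidal, locally on $X$ we can write
$$\sigma=u\cdot(d\log x_{1}\wedge\dots\wedge d\log x_{n})^{m},$$
where $n=\dim F$, the function $u$ is regular, and the $x_{i}$ are rational functions. The form $\eta_{P}$ can also be chosen to be a wedge product of logarithmic differentials. Such products have at most simple poles along every divisor, so $\sigma$ is vertically logarithmic.

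View $\sigma$ on $X^{m}$, and let $\sigma_{S}$ be its restriction to $S$, that is, its iterated residue. This is again vertically logarithmic. To see it, work over the local ring of a divisor $P$ over $Y$. Take a log resolution of the pair together with the special fiber, which is an isomorphism at the generic point of $S$. On it $\sigma\wedge\eta_{P}^{m}$ has logarithmic poles, and hence so does its iterated residue along the strict transform of $S$.

Choose an algebraically closed field $k_{0}\subset k'$ with $\trdeg k_{0}=\Var(f)$, and a pair $(S_{0},\Delta_{0})$ over $k_{0}$ whose base change is crepant birational to $(S',\Delta')$. Write
$$\sigma_{S}=\sum c_{i}\sigma_{i},$$
where $c_{i}\in k'$ and the $\sigma_{i}$ form a basis of $H^{0}(S_{0},m(K_{S_{0}}+\Delta_{0}))$. We claim that every $c_{i}$ lies in $k_{0}$.

Take a finitely generated field $k_{1}$, with algebraic closure $k_{0}$, over which $S_{0}$ and the $\sigma_{i}$ are defined. Take a finite extension $K_{1}\subset k'$ of $\C(Y)$ that contains $k_{1}$ and the $c_{i}$, and over which the birational map is defined. Suppose that some $c_{i}$ is not in $k_{0}$. Then it has a pole along a divisorial valuation $\ord_{P}$ of $K_{1}$ that is trivial on $k_{1}$. Let $v$ be the valuation of the divisor $S_{0}\times P$. The $\sigma_{i}$ stay linearly independent over the residue field of $P$, so
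$$a_{v}(\sigma_{S}\wedge\eta_{P}^{m})=\tfrac{1}{m}\min_{i}\ord_{P}(c_{i})<0.$$
This is a contradiction, and the claim follows.

Ratios of sections of $mL$ are functions on $Z^{m}$, and $S\to Z^{m}$ is surjective. By the claim, their pullbacks to $S$ lie in the function field of the Iitaka base of $(S_{0},\Delta_{0})$. That field has transcendence degree $\kappa+\Var(f)$ over $\C$. Hence $\kappa(X,L)\leq\kappa+\Var(f)$. \qedhere
\end{step}
\end{proof}

\begin{rem}\label{remsection}
The proof gives the following supplement. There are an effective divisor $A$ on $Y$ with $\kappa(Y,A)\geq\Var(f)$, and a nonzero section $s$ of some $mL$, such that $\dv(s)\geq f^{*}A$ outside the preimage of a subset of codimension two in $Y$.

Indeed, $\C(Y)$ is algebraically closed in $\C(Z^{m})$, and $\I(L_{Z})$ is the algebraic closure of a subfield of $\C(Z^{m})$. So $k$ is stable under $\Gal(k'/\C(Y))$, and hence is algebraic over $k\cap\C(Y)$. By \eqref{eqvar}, we can choose $\Var(f)$ algebraically independent functions $\varphi_{i}\in k\cap\C(Y)$. The field of ratios of sections of multiples of $L$ is algebraically closed in $\C(X)$. So $\varphi_{i}=s_{i}/s$ for sections $s_{i},s$ of some $mL$. We take $A$ to be the smallest effective divisor that bounds the poles of all the $\varphi_{i}$.
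\end{rem}

\begin{proof}[Proof of Theorem \ref{thmviehweg}]
Apply Theorem \ref{thmmain} (1) with $N=K_{Y}+B$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corhyp}]
We may assume that $\Var(f)>0$. We apply the construction of Viehweg and Zuo \cite{vz} to the section in Remark \ref{remsection}. The reduced boundary makes it necessary to use mixed Hodge structures.

Compactify the family to $f\colon(X,\Delta)\to(Y,B)$, with $B=Y\setminus V$ and with $f^{-1}(B)$ added to the boundary with coefficient one. We may assume that $B$ and $D=\Supp\Delta$ have simple normal crossings. Put $n=\dim F$ and $\mathcal{L}=\mathcal{O}_{X}(K_{X}+D-f^{*}(K_{Y}+B))$. Take $s$, $m$ and $A$ as in Remark \ref{remsection}, and view $s$ as a section of $\mathcal{L}^{m}$.

\setcounter{step}{0}
\begin{step}
The $m$-th roots of $s$ form a finite \'etale cover $\widetilde{U}$ of $X\setminus(D\cup\Supp\dv(s))$. Over a dense open set $V_{0}\subset V$, this cover has a relative simple normal crossing compactification. The $n$-th cohomology of its fibers is an admissible graded polarizable variation of mixed Hodge structure on $V_{0}$ \cite{sz}. Let $W$ be the weight filtration, put $\mathcal{E}^{p}=\Gr_{F}^{n-p}$, and let $\theta$ be the Higgs field. The tautological root of $s$ is a relative logarithmic $n$-form, so it gives a nonzero section $\omega$ of $\mathcal{E}^{0}$.

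Let $\mathcal{N}^{p}$ be the image of
$$T_{Y}(-\log B)^{\otimes p}\longrightarrow\mathcal{E}^{p}\otimes\C(Y),\qquad\xi_{1}\otimes\dots\otimes\xi_{p}\longmapsto\theta(\xi_{1})\cdots\theta(\xi_{p})\omega.$$
It is a torsion-free coherent sheaf on $Y$. Fix the largest $p$ with $\mathcal{N}^{p}\neq0$, and let $\mathcal{N}_{w}$ be the graded pieces of $\mathcal{N}^{p}$ for the filtration induced by $W$. Generically, $\mathcal{N}_{w}$ lies in the kernel of the Higgs field of the pure variation $\Gr^{W}_{w}$. We give it the Hodge metric.
\end{step}

\begin{step}
Let $P\subset Y$ be a prime divisor, with local equation $y$ and coefficient $c$ in $A$. We show that near a general point of $P$, every local section $u$ of $\mathcal{N}_{w}$ satisfies
\begin{equation}\label{eqgrowth}
\|u\|=O\bigl(|y|^{c/m}\,\bigl|\log|y|\bigr|^{l}\bigr)\quad\text{for some }l.
\end{equation}
If we replace $s$ by $y^{-c}s$, then after extracting a root of $y$ the variation is unchanged and $\omega$ is multiplied by $y^{-c/m}$. So we may assume that $c=0$ and that $s$ is regular over the generic point of $P$.

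Over a neighborhood of that point, $(X,D)\to(Y,B)$ is log smooth in the toroidal sense. Put
$$\mathcal{G}^{j}=R^{j}f_{*}\bigl(\Omega^{n-j}_{X/Y}(\log D)\otimes\mathcal{L}^{-1}\bigr).$$
Then $\mathcal{G}^{0}=\mathcal{O}_{Y}$, and the logarithmic cotangent sequence gives connecting maps $\mathcal{G}^{j}\to\mathcal{G}^{j+1}\otimes\Omega^{1}_{Y}(\log B)$.

After a base change $\nu$ ramified along $P$, choose a semistable compactification of $\widetilde{U}$ that maps to $X$. On it, the root of $s$ is a regular section of the pullback of $\mathcal{L}$. Pulling back forms and multiplying by this root gives maps from $\nu^{*}\mathcal{G}^{j}$ to the logarithmic Hodge bundles of the semistable model. These maps send $1$ to $\omega$. They come from a morphism of cotangent sequences, so they are compatible with the connecting maps and $\theta$.

By \cite{sz}, these Hodge bundles are the canonical extensions of the $\nu^{*}\mathcal{E}^{j}$, and their weight-graded pieces are the canonical extensions of the pure Hodge bundles. Hence $u$ pulls back to a regular section of such an extension. The norm estimates of \cite{schmid} now give \eqref{eqgrowth}.
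\end{step}

\begin{step}
Let $r_{w}$ be the rank of $\mathcal{N}_{w}$, and let $\delta$ be a local generator of its determinant. By Griffiths' curvature formula, a subbundle of the kernel of the Higgs field is seminegative. So
$$\log\|\delta\|-\tfrac{r_{w}c}{m}\log|y|$$
is plurisubharmonic on a dense Zariski open set. By \eqref{eqgrowth}, it is bounded above by a multiple of $\log\bigl|\log|y|\bigr|$ near a general point of $P$. It therefore extends plurisubharmonically across these points, and then across the remaining set of codimension two. Thus $-c_{1}(\mathcal{N}_{w})-\frac{r_{w}}{m}A$ is pseudo-effective. Summing over $w$, we find that
\begin{equation}\label{eqpseff}
-c_{1}(\mathcal{N}^{p})-\tfrac{r}{m}A\quad\text{is pseudo-effective, where }r={\rm rank}\,\mathcal{N}^{p}.
\end{equation}
Since $\mathcal{N}^{0}\simeq\mathcal{O}_{Y}$ and $A\neq0$, we have $p>0$. The dual of $\mathcal{N}^{p}$ is a subsheaf of $\Omega^{1}_{Y}(\log B)^{\otimes p}$.

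We finish with two theorems of Campana and P\u{a}un \cite{cp}. The first says that $K_{Y}+B$ is big if a positive tensor power of $\Omega^{1}_{Y}(\log B)$ has a subsheaf with big determinant. If $\Var(f)=\dim V$, then $A$ is big, so \eqref{eqpseff} gives (1).

The second says that if $K_{Y}+B$ is pseudo-effective, then every torsion-free quotient of such a tensor power has pseudo-effective determinant. Suppose that $\overline{\kappa}(V)\geq0$, and apply this to the quotient by the saturation of the dual of $\mathcal{N}^{p}$. Together with \eqref{eqpseff}, it shows that $b(K_{Y}+B)-A$ is pseudo-effective for some $b>0$. By \cite[V, 2.7]{nakayama}, the numerical dimension then satisfies $\kappa_{\sigma}(Y,K_{Y}+B)\geq\kappa(Y,A)$. By Theorem \ref{thmgmm},
$$\overline{\kappa}(V)=\kappa_{\sigma}(Y,K_{Y}+B)\geq\kappa(Y,A)\geq\Var(f).$$
This proves (2). \qedhere
\end{step}
\end{proof}

\begin{thebibliography}{99}

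\bibitem{ak} D.~Abramovich, K.~Karu, Weak semistable reduction in characteristic 0, Invent. Math. \textbf{139} (2000), 241--273.

\bibitem{ambro} F.~Ambro, The moduli b-divisor of an lc-trivial fibration, Compos. Math. \textbf{141} (2005), 385--403.

\bibitem{bfmt} B.~Bakker, S.~Filipazzi, M.~Mauri, J.~Tsimerman, Baily--Borel compactifications of period images and the b-semiampleness conjecture of Prokhorov and Shokurov, preprint (2025).

\bibitem{bfpt} F.~Bernasconi, S.~Filipazzi, Zs.~Patakfalvi, N.~Tsakanikas, A counterexample to the log canonical Beauville--Bogomolov decomposition, preprint (2024).

\bibitem{cp} F.~Campana, M.~P\u{a}un, Foliations with positive slopes and birational stability of orbifold cotangent bundles, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{129} (2019), 1--49.

\bibitem{fg} O.~Fujino, Y.~Gongyo, On the moduli b-divisors of lc-trivial fibrations, Ann. Inst. Fourier \textbf{64} (2014), 1721--1735.

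\bibitem{hashizume} K.~Hashizume, Log Iitaka conjecture for abundant log canonical fibrations, arXiv preprint (2019).

\bibitem{hjl} Z.~Hu, Y.~Ji, K.~Liu, Log abundance via pluricanonical nonvanishing, arXiv:2612.25116.

\bibitem{im} V.~A.~Iskovskikh, Yu.~I.~Manin, Three-dimensional quartics and counterexamples to the L\"uroth problem, Mat. Sb. \textbf{86} (1971), 140--166.

\bibitem{kawamata} Y.~Kawamata, Minimal models and the Kodaira dimension of algebraic fiber spaces, J. Reine Angew. Math. \textbf{363} (1985), 1--46.

\bibitem{kollar-subadd} J.~Koll\'ar, Subadditivity of the Kodaira dimension: fibers of general type, in: Algebraic geometry, Sendai, 1985, Adv. Stud. Pure Math. \textbf{10} (1987), 361--398.

\bibitem{kollar-sing} J.~Koll\'ar, \emph{Singularities of the minimal model program}, Cambridge Tracts in Math. \textbf{200}, Cambridge Univ. Press, 2013.

\bibitem{kp} S.~J.~Kov\'acs, Zs.~Patakfalvi, Projectivity of the moduli space of stable log-varieties and subadditivity of log-Kodaira dimension, J. Amer. Math. Soc. \textbf{30} (2017), 959--1021.

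\bibitem{nakayama} N.~Nakayama, \emph{Zariski-decomposition and abundance}, MSJ Memoirs \textbf{14}, Math. Soc. Japan, 2004.

\bibitem{openai-abundance} OpenAI, Log abundance in characteristic zero, preprint (2026), github.com/openai/math.

\bibitem{openai-iitaka} OpenAI, Orbifold and logarithmic Iitaka subadditivity, preprint (2026), github.com/openai/math.

\bibitem{openai-variation} OpenAI, Logarithmic Kodaira dimension and whole-fiber variation, preprint (2026), github.com/openai/math.

\bibitem{px} Zs.~Patakfalvi, C.~Xu, Ampleness of the CM line bundle on the moduli space of canonically polarized varieties, Algebr. Geom. \textbf{4} (2017), 29--39.

\bibitem{ps} M.~Popa, C.~Schnell, Viehweg's hyperbolicity conjecture for families with maximal variation, Invent. Math. \textbf{208} (2017), 677--713.

\bibitem{schmid} W.~Schmid, Variation of Hodge structure: the singularities of the period mapping, Invent. Math. \textbf{22} (1973), 211--319.

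\bibitem{sz} J.~Steenbrink, S.~Zucker, Variation of mixed Hodge structure I, Invent. Math. \textbf{80} (1985), 489--542.

\bibitem{viehweg} E.~Viehweg, Weak positivity and the additivity of the Kodaira dimension for certain fibre spaces, in: Algebraic varieties and analytic varieties, Adv. Stud. Pure Math. \textbf{1} (1983), 329--353.

\bibitem{vz} E.~Viehweg, K.~Zuo, Base spaces of non-isotrivial families of smooth minimal models, in: Complex geometry (G\"ottingen, 2000), Springer, 2002, 279--328.

\bibitem{ww1} C.~Wei, L.~Wu, Hyperbolicity for log smooth families with maximal variation, Int. Math. Res. Not. IMRN (2023), no.~1, 708--743.

\bibitem{ww2} C.~Wei, L.~Wu, Isotriviality of smooth families of varieties of general type, arXiv:2001.08360.

\end{thebibliography}

\end{document}
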